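\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\stopthm}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Einstein metrics with prescribed topology]{Asymptotically hyperbolic Einstein metrics with prescribed topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}\label{intro}

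The renormalized volume of an asymptotically hyperbolic Einstein (AHE) manifold is linked to its topology by formulae of Gauss--Bonnet type. One reason for studying it is to learn which manifolds can carry such metrics. In this paper we show that in dimensions five and six every compact manifold with boundary does. In every dimension from four on, the same is true after a connected sum with a simply connected manifold.

Throughout, $X^{n+1}$, $n\geq 3$, is a compact connected smooth manifold with nonempty boundary $M$. We assume neither that $X$ is orientable nor that $M$ is connected. A metric $g_+$ on the interior of $X$ is AHE if $\Ric(g_+)=-ng_+$ and, for a defining function $\rho$, the metric $\rho^2g_+$ has a nondegenerate $C^2$ extension to $X$ which induces a smooth metric on $M$. The class of the induced metric is the conformal infinity. We call $g_+$ {\it strictly stable} if the operator
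$$
L=\Delta_L+2n
$$
on symmetric 2-tensors has no $L^2$ eigenvalue in $(-\infty,0]$. Here $\Delta_L$ is the Lichnerowicz Laplacian. In that case all nearby conformal classes on $M$ are also conformal infinities of AHE metrics on $X$ (\cite{Bi,Le}).

For $n$ odd, the renormalized volume $V_{g_+}$ is an invariant of $g_+$. Anderson \cite{An1} and Chang--Qing--Yang \cite{CQY2} related it to $\chi(X)$, and Chang--Fang--Graham \cite{CFG} wrote it as a curvature integral over any totally geodesic compactification. When $n=3$ and the conformal infinity has positive Yamabe constant, a suitable lower bound for $V_{g_+}$ strongly restricts $X$ (\cite{CQY1}). In any dimension, if the conformal infinity has nonnegative Yamabe constant, then
\begin{equation}\label{WY}
M\text{ is connected and }\p_{}\pi_1(M)\to\pi_1(X)\text{ is onto}
\end{equation}
(\cite{WY,CaG}). These results leave open whether the Einstein equation by itself imposes any condition on $X$. Our first result answers this in two dimensions.

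\begin{theorem}\label{main}
Every compact connected manifold of dimension $5$ or $6$ with nonempty boundary carries a strictly stable AHE metric.
\end{theorem}

For example, this applies to $S^4\times[0,1]$, to $\mathbb{CP}^2\times[0,1]$, and to the complement of a ball in any closed connected $5$- or $6$-manifold. Our second result holds in all dimensions.

\begin{theorem}\label{stable}
For every $X^{n+1}$, $n\geq3$, there is a closed simply connected manifold $N$ such that $X\#N$ carries a strictly stable AHE metric. If $n=3$, one can take $N$ to be a connected sum of copies of $S^2\times S^2$.
\end{theorem}

The connected sum changes neither the boundary nor the fundamental group. Every finitely presented group is the fundamental group of a closed $(n+1)$-manifold. Together with Thom's characterization of boundaries, this gives the following.

\begin{corollary}\label{cor}
Let $n\geq 3$.
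\begin{enumerate}
\item A nonempty closed $n$-manifold, connected or not, is the boundary of a connected AHE manifold if and only if its Stiefel--Whitney numbers vanish.
\item For each $k\geq1$, every finitely presented group is the fundamental group of a connected AHE manifold whose boundary consists of $k$ copies of $S^n$.
\end{enumerate}
\end{corollary}

Most existence results for AHE metrics fix a simple manifold and vary the conformal class. This is so for the perturbation theory of \cite{GL,Bi,Le}, and for the theory in dimension four developed in \cite{An3,ChG,MWYZ}. Other topologies have come from hyperbolic manifolds, from ans\"atze with symmetry such as \cite{Bo,CS}, from Dehn filling (\cite{Cr}), and from the boundary connected sums of Mazzeo and Pacard \cite{MP}. The paper \cite{MP} is the closest to this one. It raises the question of gluing along submanifolds of positive dimension, and notes that its method does not directly extend. The standard examples violating \eqref{WY} are hyperbolic manifolds and the warped products $dr^2+\cosh^2r\,\sigma$ over closed negative Einstein manifolds; see \cite{MM}.

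Our proofs proceed by induction over a handle decomposition of $X$. For a handle of index $m\leq n-1$ we use a family of model metrics in which the core of the handle has constant curvature $\kappa\in[-1,0]$, and we let $\kappa$ vary slowly along the core. Manifolds built from such handles alone satisfy \eqref{WY}. So the substance of the theorems is the handles of index $n$, for which there is no such family.

In place of the core $D^n$ we insert a {\it wall}: a closed, nearly Einstein manifold $\Sigma^n$ from which a large hyperbolic ball has been removed. We then cancel the unwanted topology by attaching handles of lower index to the two faces of the wall. The cancellation is exact if $\Sigma$ divides $S^{n+1}$ into two simply connected pieces, which forces $H_1(\Sigma;\Z)=0$. We produce such walls for $n=4,5$ by surgery on arithmetic hyperbolic manifolds, using Kielak's fibering theorem \cite{Ki} and the expansion theorem of Salehi Golsefidy and Varj\'u \cite{SV}.

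Several devices are borrowed. The models are of the type studied by B\"ohm \cite{Bo}. Their conformal infinities, with slowly varying $\kappa$, appear in the surgery theory for the Yamabe invariant in \cite{ADH}. Slow interpolation inside a large hyperbolic ball is due to Farrell and Jones \cite{FJ}, and our filling of cusps is the approximate metric of Anderson \cite{An2} and Bamler \cite{Ba}.

We do not know whether the summand $N$ can be omitted in dimension $4$ or in dimensions above $6$. Also, the conformal infinity is produced by the construction and is not prescribed.

\section{Model Metrics}\label{models}

Our conventions are $\Delta=\nabla^k\nabla_k$ and $(\mathring Rh)_{ij}=R_{ikjl}h^{kl}$, so that $\mathring Rg=\Ric$. If $\Ric(g)=-ng$ and $W$ denotes the Weyl tensor, then
\begin{equation}\label{L}
L=\nabla^*\nabla-2\mathring R,\qquad \mathring Rh=\mathring Wh+h-(\tr h)g.
\end{equation}
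Write $n=m+d$. For $\kappa\in[-1,0]$, let $\sigma_\kappa$ be the complete metric of constant curvature $\kappa$ on $\R^m$. On $\R^{d+1}\times\R^m$, with $r$ the radial variable in $\R^{d+1}$, consider
\begin{equation}\label{ansatz}
dr^2+a(r)^2g_{S^d}+b(r)^2\sigma_\kappa.
\end{equation}
For $\kappa=-1$, $a=\sinh r$, $b=\cosh r$, this is $\HH^{n+1}$ for every $1\leq m\leq n$.

\begin{proposition}\label{family}
Let $2\leq m\leq n-1$. The hyperbolic solution extends to a family $a_\kappa,b_\kappa$, $\kappa\in[-1,0]$, for which \eqref{ansatz} is a complete metric with $\Ric=-ng$, and which has the following properties.
\begin{itemize}
\item The functions $a_\kappa/r$ and $b_\kappa$ are smooth in $(r^2,\kappa)$ and equal $1$ at $r=0$.
\item There are smooth positive functions $A$, $B$ such that
\begin{equation}\label{asymp}
e^{-r}a_\kappa=A(\kappa)+O(e^{-2r}),\qquad e^{-r}b_\kappa=B(\kappa)+O(e^{-2r}),
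\end{equation}
together with all derivatives in $r$ and $\kappa$.
\item The function $s=1+(\kappa-b'^2)/b^2$ satisfies $0\leq s\leq1$, and
\begin{equation}\label{barrier}
\begin{split}
2\mathring W&\leq(n+1)(n-2)s,\\
-\Delta b^{1-n}&\geq\big(2+(n+1)(n-2)s\big)\,b^{1-n}.
\end{split}
\end{equation}
If $d=1$, then $s=(1+\kappa)b^{-n}$.
\end{itemize}
\end{proposition}

\begin{proof}
Set $\alpha=a'/a$, $\beta=b'/b$, $J=a^db^m$. The tangential Einstein equations are
\begin{equation}\label{ode}
(J\alpha)'=J\big(n+(d-1)a^{-2}\big),\qquad (J\beta)'=J\big(n+(m-1)\kappa b^{-2}\big).
\end{equation}
In the unknown $x=(\log(a/r),\,r\alpha-1,\,\log b,\,r\beta)$ they read $rx'=F(x,r^2,\kappa)$, with $F$ analytic and $F(0,0,\kappa)=0$. The eigenvalues of $\pa_xF(0,0,\kappa)$ are $-1$, $2-2d$, $0$, $1-d$. None is positive, so the Briot--Bouquet theorem gives a unique solution which is analytic in $(r^2,\kappa)$ and vanishes at $r=0$. By the Bianchi identity, $J^2(\Ric(\pa_r,\pa_r)+n)$ is constant, hence zero. So the metric is Einstein.

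By \eqref{ode}, $J\beta$ increases as long as $b\geq1$, and $J(\alpha-\beta)$ is nondecreasing. Thus $\alpha\geq\beta>0$. Since $\alpha'\leq n+(d-1)a^{-2}-d\alpha^2$, the solution is global and $\alpha$ is bounded for $r\geq1$. There $\beta'\geq 2-C\beta$, so $a$ and $b$ grow exponentially. Then $H=J'/J$ satisfies $H'=n^2-H^2+o(1)$, whence $H\to n$ and $\alpha,\beta\to1$.

The variables $(\alpha,\beta,a^{-2},\kappa b^{-2})$ solve an autonomous system. Its linearization at $(1,1,0,0)$ is diagonalizable, with eigenvalues $-2,-2,-n,-2n$. So they converge at the rate $e^{-2r}$, as do their derivatives in $r$ and in the initial data. Integration gives \eqref{asymp}.

Next put $u=\alpha\beta-b''/b$ and $v=b''/b-1$. The Einstein equations give
$$
(m-1)s=du+(d+1)v,\qquad a''/a=1-mv/d.
$$
Differentiating the definitions, we find $s'=-2\beta(v+s)$ and $(u+v)'=-\beta(du+nv)/d-\alpha u$. These combine to
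$$
(a^{d+1}b^{1-d}u)'=\frac{n(d-1)}{d}\,a^{d+1}b^{1-d}\beta v,\qquad (b^nv)'=d\,b^n(\alpha-\beta)u.
$$
We have $u(0)=0$ and $v(0)=(m-1)(1+\kappa)/(d+1)$. For $\kappa>-1$ it follows that $u\geq0$ and $v>0$ for all $r$, while for $\kappa=-1$ both vanish. If $d=1$, then $u=0$ and $b^nv$ is constant, which gives the formula for $s$. In all cases $s\geq0$, and $s\leq1$ because $\kappa\leq0$.

For $k\geq2$, let $W_k$ be the $O(k)\times O(m)$-invariant algebraic Weyl tensor on $\R^k\oplus\R^m$ whose mixed sectional curvatures are $-1$. The positive eigenvalues of $\mathring W_k$ are $1$ and $k+m$. Comparing mixed curvatures shows that $W=uW_d+vW_{d+1}$, where $\R^d$ is tangent to $S^d$ and the first term is absent if $d=1$. Therefore
$$
2\mathring W\leq 2nu+2(n+1)v\leq(n+1)\big(du+(d+1)v\big)\leq(n+1)(n-2)s.
$$
Finally, $\Delta\log b=n+(m-1)\kappa b^{-2}$ and $\beta^2=1-s+\kappa b^{-2}$ give
\begin{equation}\label{lapb}
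-b^{n-1}\Delta b^{1-n}=n-1+(n-1)^2s+(n-1)d|\kappa|b^{-2}.
\end{equation}
This exceeds $2+(n+1)(n-2)s$ by at least $(n-3)(1-s)\geq0$.
\end{proof}

For $n\geq4$, let $(Z,\sigma_Z)$ be the $n$-dimensional member of this family with $d=1$ and $\kappa=0$. It is the planar black hole metric on $\R^2\times\R^{n-2}$. By a {\it model} we mean one of the following Einstein $(n+1)$-manifolds, together with the indicated function $\om$:
\begin{enumerate}
\item[(a)] the upper half-space $\HH^{n+1}=\{y>0\}$, with $\om=y$;
\item[(b)] a metric from Proposition~\ref{family}, or $\HH^{n+1}$ in the form \eqref{ansatz} with $m=1$ or $m=n$, with $\om=1/\cosh r$;
\item[(c)] for $n\geq4$, the metric $dr^2+\cosh^2r\,\sigma_Z$ on $\R\times Z$, with $\om=1/\cosh r$.
\end{enumerate}

\begin{proposition}\label{liouville}
Let $\lambda\geq0$. On any model, a solution of $(L+\lambda)h=0$ with $|h|\leq C\om^{3/2}$ is zero.
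\end{proposition}

\begin{proof}
Set $Q=2$ on $\HH^{n+1}$ and $Q=2+(n+1)(n-2)s$ for the metrics of Proposition~\ref{family}. In case (c), set $Q=2+n(n-3)s_Z\cosh^{-2}r$; here the Weyl tensor is that of $Z$, rescaled. By \eqref{L} and \eqref{barrier}, $2\mathring R\leq Q$ in all cases. With $\cD=-\Delta-Q$, Kato's inequality then gives $\cD|h|\leq0$ where $h\neq0$.

We use the following consequence of the Omori--Yau maximum principle, applied to $f/\psi$. Suppose that $\psi>0$, that $|d\log\psi|$ is bounded, and that $f\leq C\psi$. If $\cD f\leq0$ and $\cD\psi\geq c\psi$ on $\{f>0\}$, with $c>0$, then $f\leq0$.

In case (a), $\cD\om^{3/2}=c_n\om^{3/2}$ with $c_n=\frac32(n-\frac32)-2>0$, so $h=0$.

In case (b), $\psi_0=b^{1-n}$ satisfies $\cD\psi_0\geq0$ by \eqref{lapb}, which also holds for $m=1,n$. In case (c), put $f_Z=b_Z^{2-n}+2/(n(n-3))$. Since $s_Z=b_Z^{1-n}\leq b_Z^{2-n}$, \eqref{barrier} on $Z$ gives $-\Delta_Zf_Z\geq n(n-3)s_Zf_Z$. Hence $\psi_0=f_Z\cosh^{1-n}r$ satisfies $\cD\psi_0\geq(n-3)\psi_0$.

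In both cases there is $r_0$ such that $\cD\om^{3/2}\geq\frac12c_n\om^{3/2}$ for $|r|\geq r_0$. Let $\Lambda$ be the supremum of $|h|/\psi_0$ over $\{|r|\leq r_0\}$, which is finite. The principle above, with $f=|h|-\Lambda\psi_0$ and $\psi=\om^{3/2}$, gives $|h|\leq\Lambda\psi_0$ everywhere. In case (c), a second application with $\psi=\psi_0$ gives $h=0$.

In case (b), suppose that $\Lambda>0$. The isometries preserving $r$ act cocompactly on $\{|r|\leq r_0\}$. After replacing $h$ by a limit of translates, we may assume that $|h|=\Lambda\psi_0$ at some point. By the strong maximum principle this holds everywhere, and the inequalities giving $\cD|h|\leq0$ are equalities. So $h/|h|$ is parallel and $2\langle\mathring Rh,h\rangle=Q|h|^2>0$. For large $r$ the curvature operator is invertible, so a parallel symmetric tensor is a multiple of $g$. This contradicts $\mathring Rg=-ng$.
\end{proof}

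\section{Gluing}\label{gluing}

Some of our manifolds are collapsed, so we use the following notion. A sequence $(Y_j,g_j,x_j)$ {\it converges locally} to a complete manifold $(Y,g)$ if there are local diffeomorphisms $\Phi_j:U_j\to Y_j$, defined on an exhaustion of $Y$, such that $\Phi_j^*g_j\to g$ smoothly on compact sets and $x_j=\Phi_j(y_j)$ for a convergent sequence $y_j$. For example, suppose that on larger and larger balls about $x_j$ the curvature tends to a constant $\kappa\leq0$ and its derivatives tend to zero. Then the exponential maps give local convergence to $\sigma_\kappa$.

A {\it wall sequence} is a sequence of closed connected Riemannian $n$-manifolds $\Sigma_j$ such that:
\begin{itemize}
\item $\Sigma_j$ contains an embedded ball of $\HH^n$ whose radius tends to infinity;
\item along any sequence of base points, a subsequence converges locally to $\HH^n$ or, if $n\geq4$, to $Z$.
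\end{itemize}
The second condition bounds the curvature and each of its derivatives uniformly. We write $\Sigma_j^\circ$ for the complement of an open ball.

\begin{theorem}\label{attach}
Suppose that $X$ carries a strictly stable AHE metric, and let $S^{m-1}\times D^{n+1-m}$ be embedded in $M$.
\begin{enumerate}
\item If $1\leq m\leq n-1$, then $X\cup(D^m\times D^{n+1-m})$ carries a strictly stable AHE metric.
\item If $m=n$ and $\Sigma_j$ is a wall sequence, then $X\cup(\Sigma_j^\circ\times D^1)$ carries a strictly stable AHE metric for all large $j$.
\end{enumerate}
\end{theorem}

We first recall three known facts. Here $C^{k,1/2}_\delta=\rho^\delta C^{k,1/2}$, with norms taken in the complete metric.
\begin{itemize}
\item (\cite{Le}, Theorem C and Proposition D) Let $g$ be asymptotically hyperbolic with a $C^{2,1/2}$ compactification. If $\lambda\geq0$ and $0<\delta<n$, then $L+\lambda:C^{2,1/2}_\delta\to C^{0,1/2}_\delta$ is Fredholm of index zero, and its kernel is the $L^2$ kernel.
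\item (\cite{Bi}; see also \cite{MP}, \S2) The operator
$$
\cN_g(h)=\Ric(g+h)+n(g+h)+\delta^*_{g+h}\big(\delta_gh+\tfrac12d\tr_gh\big)
$$
has linearization $\frac12L$ at $h=0$. If $\cN_g(h)=0$, $\Ric(g+h)<0$ and $h\in C^{2,1/2}_\delta$ with $\delta>0$, then $g+h$ is Einstein.
\item (\cite{CDLS}) In a suitable collar, an AHE metric has the form $\rho^{-2}(d\rho^2+\gamma_\rho)$, where $\gamma_\rho$ is polyhomogeneous and $\gamma_\rho=\gamma+O(\rho^2)$.
\end{itemize}

\medskip
\noindent
{\it Proof of Theorem~\ref{attach}.}
Choose $T=T_j\to\infty$ and put $\ep=e^{-T}$. In case (2) we require $4T_j$ to be at most the radius of the ball in $\Sigma_j$. Fix a smooth $\eta:\R\to[0,1]$ with $\eta=1$ on $(-\infty,2]$ and $\eta=0$ on $[3,\infty)$.

\smallskip
\noindent
{\it Step 1: The approximate metrics.}
Write the given metric as $g_+=\rho^{-2}(d\rho^2+\gamma_\rho)$ near $M$. Let $K=S^{m-1}$ be the attaching sphere and $\gamma_K$ its induced metric. Make the framing of $K$ orthonormal, and let $z\in\R^{d+1}$ be the corresponding normal coordinates. Then $\gamma^0=|dz|^2+\gamma_K$ satisfies $\gamma-\gamma^0=O(|z|)$.

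Set $R=(\rho^2+|z|^2)^{1/2}$ near $K$. Extend $\rho$ to a defining function, and extend $R$ to a positive smooth function on $X\setminus K$ with $R\geq\rho$. Put $\om=\rho/R$. Now replace $\gamma_\rho$ by
\begin{equation}\label{cutoff}
\gamma_\rho+\eta(\rho/\ep)(\gamma-\gamma_\rho)+\eta(R/\ep)(\gamma^0-\gamma).
\end{equation}
On $\{R\leq2\ep\}$ the new metric is $\rho^{-2}(d\rho^2+\gamma^0)$. Substituting $R=e^{-t}$, $\rho=R/\cosh r$ and $|z|=R\tanh r$ turns this into
\begin{equation}\label{fermi}
dr^2+\sinh^2r\,g_{S^d}+\cosh^2r\,(dt^2+e^{2t}\gamma_K).
\end{equation}

We continue the metric $dt^2+e^{2t}\gamma_K$ on $[T,2T]\times K$ to a metric $\sigma$ on $D^m$ or $\Sigma_j^\circ$, with boundary $\{t=T\}$. At the same time we define a function $\kappa$ there.
\begin{itemize}
\item If $m=1$, join the two intervals at $t=2T$, and set $\kappa=-1$.
\item If $2\leq m\leq n-1$, take $\sigma=dt^2+f(t)^2\gamma_K$ for $t\leq4T$, where $f(T)=e^T$ and $f'/f=\eta(t/T)$. Set $\kappa=-\eta(t/T)^2$. Close up with $f(4T)^2\sigma_D$ and $\kappa=0$, where $\sigma_D$ is a fixed metric on $D^m$ which is a product with $\gamma_K$ near the boundary.
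\item If $m=n$, let $t$ be the distance from the center of the ball in $\Sigma_j$. Take
$$
\sigma=dt^2+\eta(t/T)e^{2t}\gamma_K+\big(1-\eta(t/T)\big)\sinh^2t\,g_{S^{n-1}}
$$
for $t\leq4T$, and the given metric on the rest of $\Sigma_j$. Set $\kappa=-1$.
\end{itemize}
Replace $\{R<\ep\}$ by the product of this manifold with $\R^{d+1}$, carrying the metric
\begin{equation}\label{handle}
dr^2+a_\kappa(r)^2g_{S^d}+b_\kappa(r)^2\sigma.
\end{equation}
It agrees with \eqref{fermi} near $t=T$. Extend $\om$ by $1/\cosh r$, and use this function to compactify $\R^{d+1}$. We obtain a metric $g_j$ on the interior of the manifold $X_j$ in the statement. The function $\om\leq1$ is a defining function on $X_j$, and $|d\log\om|\leq C$ uniformly.

Let $\Rm_{-1}$ denote the curvature tensor of constant curvature $-1$. We claim that
\begin{equation}\label{decay}
|\nabla^k(\Rm-\Rm_{-1})|\leq C_k\om^2\qquad\text{uniformly in }j.
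\end{equation}
Consider a metric $x^{-2}(dx^2+G)$, where $G$ is independent of $x$ and has bounded curvature derivatives. Its curvature is $\Rm_{-1}+O(x^2)$. This persists under a change which is $O(x^2)$ together with its covariant derivatives. By \eqref{asymp}, the metric \eqref{handle} has this form for $r\geq1$, with $x=e^{-r}$ and $G=A(\kappa)^2g_{S^d}+B(\kappa)^2\sigma$. Near a point of the remaining part where $R=R_0$, the metric has this form after the coordinates are dilated by $R_0^{-1}$. Here one uses that the last term of \eqref{cutoff} is even in $\rho$. Where $\om$ is bounded below, \eqref{decay} is clear. This proves the claim.

\smallskip
\noindent
{\it Step 2: Their limits.}
Let $x_j\in X_j$. After passing to a subsequence, there are three possibilities.

If $\om(x_j)\to0$, the local limit is $\HH^{n+1}$ by \eqref{decay}. The functions $-\log\rho$ and $r$ are distance functions, and the shape operators of their level sets tend to the identity. Also $R/R(x_j)\to1$ on bounded balls where $R$ is defined. So $\om/\om(x_j)$ converges to a height function, and the limit is model (a).

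If $x_j$ stays in a compact subset of the interior of $X$, the limit is $(X,g_+)$ with $\om=\rho/R$.

Otherwise $r(x_j)$ is bounded, and either $R(x_j)\to0$ or $x_j$ lies in the attached piece. Near $K$, the metric given by \eqref{cutoff} differs from \eqref{fermi} by $O(R)$. The cross-sections $K$ become infinitely large, and all derivatives of $\eta(t/T)$ tend to zero. Hence the base converges locally to $\sigma_{\lim\kappa}$ or to $Z$, and the limit is a model of type (b) or (c).

All these limits are Einstein. So $\Ric(g_j)+ng_j$ and its derivatives tend to zero uniformly. Combining this with \eqref{decay} gives
\begin{equation}\label{error}
\sup\,\om^{-3/2}\,|\nabla^k(\Ric(g_j)+ng_j)|\longrightarrow0\qquad\text{for each }k.
\end{equation}

We make one more adjustment. For fixed $j$, the metric $g_j$ differs by $O(\om^2)$ from a smoothly conformally compact metric. By \eqref{decay}, the normal form of the latter (\cite{GL}) has no linear term. So near the boundary, $g_j$ differs by $O(x^2)$ from $x^{-2}(dx^2+\gamma_j-x^2P_j)$. Here $x$ is a geodesic defining function, $\gamma_j$ is a smooth boundary metric, and $P_j$ is its Schouten tensor. Use a cutoff to make $g_j$ equal to this metric in a very thin collar. As $2>3/2$, the collar can be chosen so thin that \eqref{error} and the limits above are unaffected. Now $g_j$ is smoothly conformally compact, and $|\Ric(g_j)+ng_j|=O(x^3)$ for each $j$.

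\smallskip
\noindent
{\it Step 3: Proposition~\ref{liouville} also holds on $(X,g_+)$ with $\om=\rho/R$.}
Let $h$ be a solution with $|h|\leq C\om^{3/2}$, and let $\mu(t)$ be the supremum of $\om^{-3/2}|h|$ over $\{R\leq e^{-t}\}$. We claim that there is $S$ such that $\mu(t+S)\leq\frac12\mu(t)$ for all $t\geq S$.

If not, there are $t_i\geq S_i\to\infty$ and points $x_i$ with
$$
R(x_i)\leq e^{-t_i-S_i},\qquad |h(x_i)|>\tfrac12\mu(t_i)\,\om(x_i)^{3/2}.
$$
Since $|d\log R|$ is bounded, $|h|\leq\mu(t_i)\om^{3/2}$ on larger and larger balls about $x_i$. As in Step 2, a subsequence of $(X,g_+,x_i)$ converges to a model. Then $h/|h(x_i)|$ subconverges to a nonzero solution which contradicts Proposition~\ref{liouville}.

The claim gives $|h|\leq CR^\delta\om^{3/2}\leq C\rho^\delta$ for some $\delta\in(0,1)$. By Lee's theorem $h$ is in $L^2$, so $h=0$ by strict stability.

\smallskip
\noindent
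{\it Step 4: Solving the equation.}
Let $\|h\|_k$ be the supremum over $x\in X_j$ of $\om(x)^{-3/2}$ times the $C^{k,1/2}$ norm of $\exp_x^*h$ on a ball of fixed small radius. For each $j$ this is a norm on $C^{k,1/2}_{3/2}$. Fix $\lambda_0$ such that $2\mathring R\leq\lambda_0-1$ for all the metrics $g_j$. We claim that for large $j$,
\begin{equation}\label{uniform}
\|h\|_2\leq C\|(L_{g_j}+\lambda)h\|_0,\qquad 0\leq\lambda\leq\lambda_0,
\end{equation}
with $C$ independent of $j$ and $\lambda$.

The Schauder estimates are uniform by \eqref{decay}. So if \eqref{uniform} fails, there are $h_j$ and $\lambda_j$ with $\sup\om^{-3/2}|h_j|=1$ and $\|(L_{g_j}+\lambda_j)h_j\|_0\to0$. Choose $x_j$ at which $\om^{-3/2}|h_j|\geq\frac12$. On one of the limits of Step 2, the tensors $\om(x_j)^{-3/2}h_j$ subconverge to a nonzero solution of $(L+\lambda)h=0$ with $|h|\leq C\om^{3/2}$. This contradicts Proposition~\ref{liouville} or Step 3.

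Since $L_{g_j}$ has index zero, it is invertible with uniformly bounded inverse. Write $\cN_{g_j}(h)=\cN_{g_j}(0)+\frac12L_{g_j}h+\mathcal R(h)$. Because $\om\leq1$, for small $h$, $h'$ we have
$$
\|\mathcal R(h)-\mathcal R(h')\|_0\leq C\big(\|h\|_2+\|h'\|_2\big)\|h-h'\|_2.
$$
By \eqref{error} and the contraction principle, there are solutions of $\cN_{g_j}(h_j)=0$ with $\|h_j\|_2\to0$. They are smooth in the interior. For large $j$, the metric $g_j+h_j$ has negative Ricci curvature, and so it is Einstein.

For fixed $j$, both $\cN_{g_j}(0)$ and $\mathcal R(h_j)$ lie in $C^{0,1/2}_3$. The operator $L_{g_j}$ is an isomorphism for both of the weights $3/2$ and $5/2$, so $h_j\in C^{2,1/2}_{5/2}$. Thus $g_j+h_j$ has a $C^{2,1/2}$ compactification with conformal infinity $[\gamma_j]$, and is AHE.

Finally, the operator $L$ of $g_j+h_j$ differs from $L_{g_j}$ by $o(1)$ in operator norm, so it also satisfies \eqref{uniform}. By Lee's theorem it has no $L^2$ eigenvalue in $[-\lambda_0,0]$. By \eqref{L} it has none below $-\lambda_0$.
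\stopthm

\section{Walls}\label{walls}

\begin{proposition}\label{perfect}
For $n=4,5$ there is a wall sequence of spin manifolds $\Sigma_j$ with $H_1(\Sigma_j;\Z)=0$. For $n=4$ their signatures vanish.
\end{proposition}

We will kill the first homology of a hyperbolic manifold by surgery on closed geodesics. Such a surgery can be made nearly Einstein if the geodesic has an embedded tube whose radius is much larger than the logarithm of its length. Expansion provides generators with this property, and fibering provides room to make their tubes disjoint. One long generator is left over, and it is killed by Dehn filling.

We begin with the choice of lattice. A group $G$ is RFRS if it has normal subgroups $G=G_0\supset G_1\supset\cdots$ of finite index, with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\Q)$. We use the following results.
\begin{itemize}
\item (\cite{ERT,Ag}) For $n=4,5$, the lattice $O^+(n,1;\Z)$ contains a right-angled Coxeter group with finite index, and is therefore virtually RFRS.
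\item (\cite{Ki}) Let $G$ be infinite, finitely generated and virtually RFRS, with vanishing first $L^2$-Betti number. Then a subgroup of finite index maps onto $\Z$ with finitely generated kernel. The Betti number vanishes for lattices in $O(n,1)$, $n\geq3$ (\cite{Do,Ga}).
\item (\cite{BNS}) For finitely generated $G$, the nonzero classes in $H^1(G;\Q)$ with finitely generated kernel form an open set.
\item (\cite{SV}) Suppose that a finitely generated subgroup of $GL_k(\Z)$ has a Zariski closure with perfect identity component. Then the Cayley graphs of its reductions modulo primes $p$, with respect to fixed generators, are expanders. In particular, their diameters are $O(\log p)$.
\end{itemize}

Choose an RFRS subgroup $G$ of finite index in $SO^+(n,1;\Z)$. We may take $G$ to be neat, so that it is torsion-free and all cusp sections are tori. By Selberg's lemma, applied to its preimage in $\operatorname{Spin}(n,1)$, we may also assume that $\HH^n/G$ is spin.

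An element of $G_i\setminus G_{i+1}$ is nonzero in $H_1(G_i;\Q)$, and so are its conjugates. Apply this to one parabolic element from each cusp. It follows that for large $i$, every cusp of every finite index subgroup of $G_i$ carries a nonzero class in rational first homology. By \cite{Ki} and \cite{BNS}, we obtain a subgroup $\Gamma$ of finite index in $G$ and an epimorphism $\phi:\Gamma\to\Z$ such that:
\begin{itemize}
\item $\Lambda=\ker\phi$ is finitely generated;
\item $\phi$ is nonzero on every cusp subgroup.
\end{itemize}
Since $\Lambda\supset[\Gamma,\Gamma]$, Borel's density theorem shows that \cite{SV} applies to $\Lambda$.

For a prime $p$, let $\Gamma_p\subset\Gamma$ be the kernel of reduction modulo $p$. Put
$$
\widetilde Y_p=\HH^n/(\Lambda\cap\Gamma_p),\qquad R=\sqrt{\log p}.
$$
This manifold is an infinite cyclic cover of $\HH^n/\Gamma_p$. Let $\tau$ generate its deck group. In the rest of this section, constants are independent of $p$.

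\begin{proposition}\label{tubes}
For large $p$, the group $H_1(\widetilde Y_p;\Z)$ is generated by finitely many closed geodesics with lengths in $[1,C\log p]$ whose open tubes of radius $R$ are embedded and pairwise disjoint. They can be chosen so that the tubes also miss an embedded ball of radius $R$.
\end{proposition}

\begin{proof}
Let $o=(0,\dots,0,1)$ in the hyperboloid model. Call the distance to the orbit $\Gamma o$ the {\it depth}. If $1\neq\gamma\in\Gamma_p$, then $\cosh d(o,\gamma o)$ is an integer greater than $1$ and congruent to $1$ modulo $p$. So $d(o,\gamma o)\geq\log p$. As $\Gamma_p$ is normal in $\Gamma$, every noncontractible loop in $\widetilde Y_p$ through a point of depth $D$ has
\begin{equation}\label{systole}
\text{length}\ \geq\ \log p-2D.
\end{equation}
In particular, the ball of radius $R$ about $o$ embeds. By the diameter bound and Schreier's lemma, $\pi_1(\widetilde Y_p)$ is generated by finitely many loops of length at most $C\log p$ and of depth at most $C$.

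Consider a noncontractible loop of length $\ell\leq C\log p$ and of depth $O(R)$. Suppose that it were parabolic. Put the fixed point at infinity in the half-space, and move up a distance $\log\ell$ from the highest point of a lift. The displacement there is at most $1$, contrary to \eqref{systole}. So the loop is freely homotopic to a closed geodesic.

This geodesic lies within distance $\log\ell+C$ of the loop. To see this, work in the corresponding cyclic quotient of $\HH^n$. Let $\ell_0\leq1$ be a positive lower bound for the lengths of closed geodesics in $\HH^n/\Gamma$. Suppose that a point of the geodesic is at distance $\delta\geq1$ from the loop. Then the part of the loop which projects orthogonally onto an arc of length $\ell_0$ about that point has length at least $\ell_0\cosh(\delta-1)$. Hence $\delta\leq\log\ell+C$.

Let $c$ be the underlying primitive geodesic. If its tube of radius $R$ is not embedded, then two distinct lifts of $c$ to $\HH^n$ are joined by an arc shorter than $2R$. The projection of this arc splits $c$ into two loops. Both are noncontractible because the lifts are distinct. Their homology classes add up to $[c]$, and their lengths add up to at most $\ell+4R$. By \eqref{systole} each has length at least $\frac12\log p$, so each has length at most $\ell-\frac14\log p$.

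Repeat the procedure with these two loops. It stops after a bounded number of generations. Each generation increases the depth by $O(R)$, so the assumption on the depth remains valid. We obtain finitely many geodesics $c_i$ which generate $H_1(\widetilde Y_p;\Z)$, each with an embedded tube and with length in the stated range.

It remains to make the tubes disjoint. For every $k$, the translates $\tau^kc_i$ also generate. For large $k$, their tubes miss any given compact set. So if the geodesics selected so far generate a proper subgroup, we can add some $\tau^kc_i$ which lies outside this subgroup and whose tube misses the ball and the earlier tubes. The selection terminates, because a finitely generated abelian group is Noetherian.
\end{proof}

\noindent
{\it Proof of Proposition~\ref{perfect}.}
Let $Y=\widetilde Y_p/\langle\tau^k\rangle$, with $k$ so large that the tubes and the ball embed disjointly. Let $\phi_p:\Gamma_p\to\langle\tau\rangle=\Z$ be the quotient map. Then $\psi=\phi_p/k$ gives an exact sequence
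\begin{equation}\label{exact}
H_1(\widetilde Y_p;\Z)\longrightarrow H_1(Y;\Z)\stackrel{\psi}{\longrightarrow}\Z\longrightarrow0.
\end{equation}

We first fill the cusps. The image under $\phi_p$ of a cusp subgroup of $\Gamma_p$ is $e\Z$, for one of finitely many integers $e>0$. Take $k$ divisible by all the numbers $2e$. For each cusp of $Y$, choose $\gamma$ in the corresponding cusp subgroup of $\Gamma_p$ with $\phi_p(\gamma)=e$, and put $\zeta=\gamma^{k/e}$. Then $\psi(\zeta)=1$, so $\zeta$ is primitive in the cusp lattice of $Y$. Cut the cusps off along the preimages of fixed horospherical tori of $\HH^n/\Gamma_p$ which lie beyond the images of the tubes and the ball. The lengths $|\zeta|$ on these preimages tend to infinity with $k$.

The cover of such a torus corresponding to $\langle\zeta\rangle$ is isometric to the level set $\{r=r_*\}$ of $Z$, where $2\pi a_Z(r_*)=|\zeta|$. Its deck group $\Z^{n-2}$ extends to a free isometric action on $Z$. Attach $\{r\leq r_*\}/\Z^{n-2}\cong D^2\times T^{n-2}$, and join the two metrics by a cutoff on a collar of unit width. By \eqref{asymp}, their difference there tends to zero with all derivatives as $k\to\infty$. Choose $k=k(p)$ so large that this difference tends to zero, and $r_*$ to infinity, as $p\to\infty$.

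The filled manifold is spin. Indeed, relative to the flat framing, a spin structure on a cusp is a homomorphism from its lattice to $\Z/2$. It extends over the filling exactly when it is nonzero on $\zeta$. The structure pulled back from $\HH^n/\Gamma_p$ vanishes on every $\zeta$, because $k/e$ is even. So its twist by $\psi$ extends over all the fillings.

Next consider one of the tubes, about a geodesic of length $\ell$. Trivialize its normal bundle by means of a logarithm $E\in\mathfrak{so}(n-1)$ of the holonomy, with $|E|\leq C$. Adding $2\pi$ to one rotation angle of $E$ changes the framing. So we can arrange that surgery with this framing preserves the spin structure. For $\theta\in\R/\Z$ and $\vartheta\in S^{n-2}$, consider metrics
\begin{equation}\label{tube}
dr^2+e^{2r}\Big(e^{2\xi_1(r)}d\theta^2+e^{2\xi_2(r)}\big|d\vartheta+\xi_3(r)E\vartheta\,d\theta\big|^2\Big).
\end{equation}
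The tube has this form with
$$
e^{r+\xi_1}=\ell\cosh r,\qquad e^{r+\xi_2}=\sinh r,\qquad\xi_3=1.
$$
We obtain a smooth metric on $\R^2\times S^{n-2}$ by taking, for $r\geq\log R$,
$$
e^{r+\xi_1}=2\pi a_Z(r-\log R),\qquad e^{r+\xi_2}=R\,b_Z(r-\log R),\qquad\xi_3=0.
$$
This is $Z$ with its flat factor replaced by a sphere of radius $R$. Its local limits are $Z$ and $\HH^n$.

On $R/4\leq r\leq R$, both sets of functions $\xi_i$ are $O(\log\log p)=o(R)$, and their derivatives tend to zero. Start with the tube and move inward. First turn $\xi_3$ off over $[R/2,3R/4]$, where $\xi_2-\xi_1\leq0$. Then pass to the second pair $\xi_1,\xi_2$ over $[R/4,R/2]$. Use fixed cutoff functions of $r/R$ in both steps.

All derivatives of the resulting $\xi_i$ tend to zero. Each level set of $r$ is locally the product of a line and a sphere of radius comparable to $e^r$. So in this range the curvature of \eqref{tube} tends to $-1$, and its derivatives tend to zero.

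Do this in every tube, and call the result $\Sigma_p$. The ball has not been touched, and the only local limits are $\HH^n$ and $Z$. So the $\Sigma_p$ form a wall sequence of spin manifolds. The surgeries kill the image of $H_1(\widetilde Y_p;\Z)$, and the fillings kill a class with $\psi=1$. By \eqref{exact}, $H_1(\Sigma_p;\Z)=0$.

If $n=4$, the signature of $Y$ vanishes, since its Pontryagin form is zero and flat tori have zero $\eta$-invariant (\cite{LR}). Filling preserves the signature by Novikov additivity, and surgery preserves it by cobordism invariance.
\stopthm

\section{Cancellation}\label{cancel}

In this section homology has integer coefficients unless others are indicated. The next statement uses only classical surgery theory; compare \cite{Co} for $n=4$.

\begin{proposition}\label{embed}
Let $\Sigma$ be a closed connected spin manifold of dimension $n=4$ or $5$ with $H_1(\Sigma)=0$. If $n=4$, assume that its signature is zero. Then $S^{n+1}=A\cup_\Sigma B$ for compact simply connected manifolds $A$, $B$ with boundary $\Sigma$.
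\end{proposition}

\begin{proof}
There are no exotic spheres of dimension $5$ or $6$. So it suffices to find simply connected $A$, $B$ whose union is a homology sphere.

Let $n=5$. Attach 2-handles to $\Sigma\times[0,1]$ along generators of $\pi_1(\Sigma)$, with spin framings. The resulting cobordism $U_1$ and its new end $\Sigma'$ are simply connected. Since $H_1(\Sigma)=0$, the map $H_2(\Sigma')\cong H_2(U_1)\to H_2(U_1,\Sigma)$ is onto. Represent lifts of a basis by disjoint embedded spheres in $\Sigma'$. They have trivial normal bundles because $\Sigma'$ is spin. Attaching 3-handles along them gives a simply connected homology cobordism $U$ from $\Sigma$ to a simply connected spin manifold $\Sigma^+$.

By Smale \cite{Sm}, $\Sigma^+$ is determined by $H_2(\Sigma^+)$, which has the form $\Z^k\oplus F\oplus F$ with $F$ finite. Embed in $S^6$ a wedge of 2-spheres and complexes $S^2\cup_l e^3$ whose second homology is $\Z^k\oplus F$. Its smooth regular neighborhood $A^+$, the complementary region $B^+$, and their common boundary are simply connected. By Alexander duality, the boundary has second homology $\Z^k\oplus F\oplus F$, so it is $\Sigma^+$. The Mayer--Vietoris sequence now shows that $A=U\cup A^+$ and $B=U\cup B^+$ are as required.

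Let $n=4$. The intersection form is even and unimodular of signature zero. So $H_2(\Sigma)=\Pi_A\oplus\Pi_B$ with both summands isotropic. Let $f:\Sigma\to\mathcal K=K(\Pi_A,2)$ induce the projection to $\Pi_A$. All products of classes in $f^*H^2(\mathcal K)$ vanish, so $f_*[\Sigma]=0$.

The signature and the fundamental class together detect $\Omega_4^{\rm Spin}(\mathcal K)$. Indeed, the only other term in the Atiyah--Hirzebruch spectral sequence is $H_2(\mathcal K;\Z/2)$, and it is killed by the differential dual to $Sq^2$. Thus $f$ extends over a spin manifold $A$ with boundary $\Sigma$. By surgery we make $A$ simply connected. Construct $B$ in the same way from $\Pi_B$. For $N=A\cup_\Sigma B$, the Mayer--Vietoris sequence gives
\begin{equation}\label{kernels}
H_2(N)\cong\ker\big(H_2(A)\to\Pi_A\big)\oplus\ker\big(H_2(B)\to\Pi_B\big).
\end{equation}

A class in either summand is represented by a framed 2-sphere in the interior of $A$ or $B$. Surgery on it preserves all the properties used to obtain \eqref{kernels}. By \cite{KM}, \S5, surgery on a generator of an infinite cyclic direct summand removes that summand from $H_2(N)$. If $H_2(N)$ is finite, surgery on a nonzero class raises the rank and strictly lowers the order of the torsion subgroup. Alternating these two steps, we reach $H_2(N)=0$.
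\end{proof}

\noindent
{\it Proof of Theorems~\ref{main} and \ref{stable}.}
Take a handle decomposition of $X$ with one 0-handle and no $(n+1)$-handles. The hyperbolic metric on the 0-handle is strictly stable, since \eqref{L} and Kato's inequality give $L\geq n^2/4-2>0$. Handles of index at most $n-1$ are covered by Theorem~\ref{attach}(1). So suppose that $X_0$ carries a strictly stable AHE metric, and that $X_1$ is obtained from it by attaching an $n$-handle.

Let $\Sigma$ be a member of a wall sequence for which $X_0\cup(\Sigma^\circ\times D^1)$ carries a strictly stable AHE metric, as in Theorem~\ref{attach}(2). Suppose that $\Sigma=\pa A=\pa B$, where $A$ and $B$ are simply connected and satisfy:
\begin{itemize}
\item[($*$)] the complement of a ball is built from a collar of $\Sigma$ by handles of indices between $1$ and $n-1$.
\end{itemize}
For $n\geq4$, condition ($*$) is automatic. Starting from the boundary of the ball, one cancels the handles of indices $0$ and $n+1$, trades the 1-handles for 3-handles (\cite{Mi}, Theorem 8.1), and turns the decomposition over.

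By general position, these handles can be taken to avoid the disk $\Sigma\setminus\Sigma^\circ$. Attach those of $A$ to one face of $\Sigma^\circ\times D^1$, and those of $B$ to the other. By Theorem~\ref{attach}(1), the resulting manifold carries a strictly stable AHE metric.

Altogether we have attached to $X_0$ the complement in $A\cup_\Sigma B$ of two balls and a tube $D^n\times D^1$ joining them. The removed set is a ball, in whose boundary $S^{n-1}\times D^1$ lies in the standard way. Its complement is therefore $(D^n\times D^1)\#(A\cup_\Sigma B)$, and the manifold obtained is
$$
X_1\,\#\,(A\cup_\Sigma B).
$$
For $n=4,5$, Propositions~\ref{perfect} and \ref{embed} let us take $A\cup_\Sigma B=S^{n+1}$. This proves Theorem~\ref{main}.

For Theorem~\ref{stable}, start from a closed stably parallelizable hyperbolic $n$-manifold (\cite{Su}). By residual finiteness, it has finite covers whose injectivity radii tend to infinity, and these form a wall sequence. Each cover is an oriented boundary, since its characteristic numbers vanish. By surgery it bounds a simply connected manifold $A$, and we take $B=A$. If $n=3$, choose $A$ to consist of a 0-handle and evenly framed 2-handles (\cite{Ka}). Then ($*$) holds, and the double of $A$ is a connected sum of copies of $S^2\times S^2$.

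The connected sums do not change the boundary, so the induction continues through the remaining handles. We take $N$ to be the connected sum of the doubles which occur.
\stopthm

\end{document}
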